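\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ei}{Ei}

\begin{document}

\title[Bosonization and screening beyond $\beta=2$]{Bosonization and screening for Coulomb gases on Riemann surfaces beyond $\beta=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fluid phase of the two-dimensional one-component plasma extends to an interval of inverse temperatures $\beta>2$. On every closed Riemann surface the correlations decay exponentially and have a universal local limit, and the free energy has the expansion predicted by Jancovici--Manificat--Pisani and Zabrodin--Wiegmann, through the constant term. The proof uses bosonization to write the partition function as an average of determinants of Dolbeault laplacians over a random gauge field.
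\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemann surface of genus $g$ and Euler characteristic $\chi$. Fix a conformal metric $\rho$ of area one, with area form $dA$, distance $d$ and laplacian $\Delta\ge0$. Let $G(x,y)$ be the kernel of $2\pi\Delta^{-1}$ on functions of mean zero, and let $m(x)=\lim_{y\to x}(G(x,y)+\log d(x,y))$. The \emph{Coulomb gas}, or one-component plasma, at inverse temperature $\beta$ in a smooth real potential $\varphi$ is the measure
\begin{equation}\label{eq:gas}
\frac1{N!}\exp\Bigl(-\beta\sum_{i<j}G(x_i,x_j)-\frac\beta2\sum_i m(x_i)+\sum_i\varphi(x_i)\Bigr)\prod_i dA(x_i)
\end{equation}
on $M^N$, divided by its total mass $Z_N(\beta,\varphi)$. For $\beta=2$, the bosonization formula \cite{ABMNV,Fa} expresses \eqref{eq:gas} through determinants of Dolbeault laplacians $\square_L=2\dbar_L^*\dbar_L$. Wentworth \cite{W} obtained the constants in that formula from his gluing theorem. In this paper we use the formula to study the gas at $\beta>2$.

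The gas is expected to be a fluid with exponentially decaying correlations on a long range of $\beta$. This screening hypothesis underlies the theory of Laughlin's states, which correspond to $\beta=4,6,\dots$. For all $\beta$, the planar gas is known to be hyperuniform \cite{Le} and to have Gaussian macroscopic fluctuations \cite{LS,BBNY}. Exponential decay is classical at $\beta=2$. Boursier and Lebl\'e \cite{BL} recently proved it for $\beta\le2$, together with the existence of an infinite volume limit. The older proofs of Debye screening \cite{BF,Im} concern weakly coupled systems in three dimensions. We know of no earlier result of this kind for $\beta>2$.

To state the main result, let $\tau_r$ denote the truncated $r$-point correlation function of the gas, as defined in \eqref{eq:tau}.

\begin{theorem}\label{thm:screening}
There is an absolute constant $\beta_*>2$, and for each $\beta\in[2,\beta_*]$ a point process $\Pi_\beta$ on $\C$, with the following properties.
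\begin{enumerate}
\item $\Pi_\beta$ has intensity one and is invariant under rigid motions. Its truncated correlation functions satisfy
$$|\tau_r^\infty(\zeta_1,\dots,\zeta_r)|\le (Cr)^r e^{-c\diam\{\zeta_i\}}$$
with absolute constants $C,c>0$.
\item For every $(M,\rho,\varphi)$ there are $C_r,c_M>0$ such that, for all large $N$,
$$|\tau_r(x_1,\dots,x_r)|\le C_rN^r e^{-c_M\sqrt N\diam\{x_i\}}.$$
\item If $z$ is a holomorphic coordinate centered at $p\in M$, with $dA=d^2z$ at $p$, then the point process $\{\sqrt N z(x_i)\}$ converges in law to $\Pi_\beta$.
\end{enumerate}
\end{theorem}

Jancovici, Manificat and Pisani \cite{JMP} predicted that the free energy of a screening Coulomb system contains a term $\chi\log N$ with a universal coefficient. Zabrodin and Wiegmann \cite{ZW} predicted that the constant term involves the determinant of the laplacian. For closed surfaces see also \cite{FK,CLW}. The case $\beta=2$ on closed surfaces is treated in \cite{KMMW,SY,Bo}, and Bourgoin's proof \cite{Bo} uses \cite{W}. We prove the conjecture on the whole interval $[2,\beta_*]$.

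\begin{theorem}\label{thm:free}
There are functions $\mathsf f,\mathsf c$ on $[2,\beta_*]$ such that for every $(M,\rho,\varphi)$,
\begin{align*}
\log Z_N(\beta,\varphi)={}&\Bigl(\frac\beta4-1\Bigr)N\log N+\Bigl(\mathsf f(\beta)+\int_M\varphi\,dA\Bigr)N-\frac{\chi}{12}\log N\\
&+\frac12\log\bigl(\beta\Det^*\Delta\bigr)+\frac1{4\pi\beta}\int_M|\nabla\varphi|^2dA+\mathsf c(\beta)\chi+O\Bigl(\frac{\log N}N\Bigr).
\end{align*}
Here $\Det^*\Delta$ is the zeta regularized product of the nonzero eigenvalues.
\end{theorem}

Potentials of size $N$ are included as long as their equilibrium measure is smooth and positive on all of $M$. One takes that measure as the area form and applies \eqref{eq:rules} below.

Several classical predictions follow. The sum rules and the perimeter law are derived in the physics literature from clustering assumptions \cite{Ma}. Part (3) was predicted by Jancovici \cite{Ja} from a first order calculation. It shows that the gas ceases to be negatively correlated as soon as $\beta$ exceeds $2$.

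\begin{corollary}\label{cor:rules}
Let $\beta\in[2,\beta_*]$ and $h_\beta(\zeta)=\tau_2^\infty(0,\zeta)$.
\begin{enumerate}
\item $\int h_\beta=-1$, $\ \int|\zeta|^2h_\beta=-2/\pi\beta$, and $\ \int|\zeta|^4h_\beta=-4(4-\beta)/(\pi\beta)^2$.
\item For a bounded smooth domain $U$, the variance of the number of points of $\Pi_\beta$ in $RU$ is asymptotic to a positive multiple of the perimeter of $RU$ as $R\to\infty$.
\item If $\beta>2$, then $h_\beta$ takes both signs.
\end{enumerate}
\end{corollary}

The idea of the proof is that the long range part of the interaction $(\beta-2)G$ is produced by twisting $L$ with a Gaussian gauge field. This is the mechanism of Coleman's treatment of the Thirring model \cite{Co}. The field can be chosen with finite range of dependence. The Dolbeault laplacian on $(0,1)$-forms has a spectral gap, so its determinant depends almost locally on the field, and a cluster expansion applies. For $\beta>2$ the field is imaginary, and no positivity is available. In its place we use an upper bound for determinants in complex gauge fields (Lemma \ref{lem:stability}) and the zeros of holomorphic sections (Lemma \ref{lem:F}). The treatment of determinants is modeled on work on the Yukawa model \cite{Se,MS}.

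The method has two limitations. The number $\beta_*-2$ is small and we do not compute it, so Laughlin's values are not reached. Also, we do not treat droplets with a boundary.

\section{The gas in a random gauge field}

\subsection{Bosonization for arbitrary metrics}
In this subsection the area of $\rho$ is arbitrary, and $K$ is its Gauss curvature. For a smooth real $2$-form $\mu$ of total mass $N\ge g$, set
$$H(x;\mu)=\sum_{i<j}G(x_i,x_j)+\frac12\sum_im(x_i)-\sum_i\int G(x_i,\cdot)\mu+\frac12\iint G\,\mu\,\mu .$$
This is the energy of the neutral charge $q=\sum\delta_{x_i}-\mu$. It does not change if $G(x,y)$ is replaced by $G(x,y)+a(x)+a(y)$. Consequently,
\begin{equation}\label{eq:rules}
\begin{split}
H_{e^{2\sigma}\rho}(x;\mu)&=H_\rho(x;\mu)+\tfrac12\sum\sigma(x_i),\\
H\bigl(x;\mu+\tfrac1{2\pi}\Delta\psi\,dA\bigr)&=H(x;\mu)-\sum\psi(x_i)+\int\psi\mu+\frac1{4\pi}\int|\nabla\psi|^2dA .
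\end{split}
\end{equation}

Let $\mathcal P(\mu)$ be the set of isomorphism classes of hermitian holomorphic line bundles with Chern form $c_1(L,h)=\mu-K\,dA/4\pi$. The Jacobian acts simply transitively on it, and $dL$ denotes the invariant probability measure. These bundles have degree $N+g-1$, so $h^0(L)=N$ and $h^1(L)=0$. Let $P_L$ be the orthogonal projection onto $H^0(L)$.

\begin{proposition}\label{prop:bose}
There is a constant $C_{g,N}>0$ such that for all $\rho$ and $\mu$,
$$\int_{\mathcal P(\mu)}\Det^*\square_L\,\det[P_L(x_i,x_j)]_{i,j\le N}\,dL=C_{g,N}\Bigl(\frac{\Det^*\Delta}{\area(M)}\Bigr)^{-1/2}e^{-2H(x;\mu)}.$$
For $g\ge1$,
$\ \log C_{g,N}=-\tfrac12\log2-N\log2\pi+\chi\bigl(\tfrac18-3\zeta'(-1)-\tfrac14\log2\pi\bigr)$.
\end{proposition}

\begin{proof}
For a basis $\omega_i$ of $H^0(L)$ we have $\det[P_L(x_i,x_j)]=\|\det\omega_i(x_j)\|^2/\det\langle\omega_i,\omega_j\rangle$. Put $I(\sigma)=\frac1{12\pi}\int(|\nabla\sigma|^2+2K\sigma)dA$. By the anomaly formula \cite[\S2.4]{W}, the substitutions $h\mapsto e^\psi h$ and $\rho\mapsto e^{2\sigma}\rho$ change the logarithm of the left side by
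$$\sum\psi(x_i)-\int\psi\mu-\frac1{8\pi}\int|\nabla\psi|^2dA\qquad\text{and}\qquad-\int\sigma\,c_1(L,h)-I(\sigma),$$
respectively. They add $\Delta\psi\,dA/4\pi$ and $\Delta\sigma\,dA/4\pi$ to $\mu$. By Polyakov's formula, the second changes $\log(\Det^*\Delta/\area)$ by $-I(\sigma)$. Now \eqref{eq:rules} shows that the right side changes as the left side does. So it is enough to treat one pair $(\rho,\mu)$.

For $g=0$, take the round metric and use Vandermonde's identity. For $g\ge1$, take the Arakelov metric and admissible $h$, and compute $H$ with the Arakelov Green's function. Then \cite[(1.3) and Cor.\ 1.4]{W} state that the integrand on the left is
$$(2\pi)^{g+1-N}e^{c_g/4}\Bigl(\frac{\Det^*\Delta}{\area(M)\det\operatorname{Im}\Omega}\Bigr)^{-1/2}e^{-2H}\,\|\vartheta\|^2\Bigl([L]-\sum x_i-\delta\Bigr).$$
Here $\Omega$ is the period matrix, $\delta$ is the Riemann divisor, and $c_g=-8\log2\pi+(g-1)(24\zeta'(-1)-1-2\log\pi)$. The mean of $\|\vartheta\|^2$ on the Jacobian is $\det(2\operatorname{Im}\Omega)^{-1/2}$.
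\end{proof}

\subsection{The microscopic scale}\label{sec:micro}
Let $\rho_1$ be a conformal metric of area one, and let $\nu$ be a real function with $\int\nu\,dA_1\in\mathbb Z$. We allow $(\rho_1,\nu)$ to vary in a family that is compact in the $C^\infty$ topology. For a large integer $k$, put
$$\rho=k\rho_1,\qquad\mu=(1+\nu/k)\,dA,\qquad N=k+\int\nu\,dA_1 .$$
Until the end of Section \ref{sec:fact}, all geometric quantities refer to $\rho$. The functions $K$ and $\nu/k$ and all their derivatives are $O(1/k)$. The injectivity radius and the diameter are of order $\sqrt k$. A ball of radius $r$ has area at most $\pi r^2e^{o(1)r}$.

The letters $C,c,\kappa$ denote absolute positive constants, and estimates are asserted for large $k$. The threshold for $k$, the constants in $O(e^{-c_M\sqrt k})$, and $c_M>0$ may depend on the family.

Choose a maximal $1$-separated set $\Lambda\subset M$. Let $Q_p\subset\overline B(p,1)$, $p\in\Lambda$, be the Voronoi cells, and let $Q_X=\bigcup_{p\in X}Q_p$. Normalizing a fixed bump function of $d(\cdot,p)$ gives a partition of unity $\psi_p$, supported in $B(p,2)$, with bounded derivatives. For a bounded measurable $f:M\to\C$, put $\|f\|=\max_p\int_{Q_p}|f|\,dA$ and
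$$Z(\beta,f)=\frac1{N!}\int_{M^N}e^{-\beta H(x;\mu)}\prod_i(1+f(x_i))\,dA(x_i).$$
This is holomorphic for $\operatorname{Re}\beta>0$. When $Z(\beta,0)\ne0$, the truncated correlation functions are the continuous symmetric functions defined by
\begin{equation}\label{eq:tau}
\log\frac{Z(\beta,f)}{Z(\beta,0)}=\sum_{r\ge1}\frac1{r!}\int_{M^r}\tau_r(x)\prod_if(x_i)\,dA(x_i).
\end{equation}

\subsection{Averaging over gauge fields}
Let $w$ be the Fourier transform of an even smooth probability density supported in $[-\frac12,\frac12]$. Put $W=w(\sqrt\Delta)$, acting on functions and, through the Hodge laplacian, on $1$-forms. Let $u$ be the kernel of $2\pi(1-W^2)/\Delta$ on functions. By finite propagation speed \cite{CGT}, the kernels $W$ and $u$ are supported in $d\le\frac12$ and $d\le1$, and they depend only on the nearby geometry. The kernel $W$ is smooth with bounded derivatives. Since $\Delta u=2\pi(\delta-W^2)$, the function $u+\log d$ is bounded for $d\le1$.

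Up to a constant, $G=GW^2+u$. Hence
\begin{equation}\label{eq:split}
H(x;\mu)=\tfrac12\langle q,GW^2q\rangle+\sum_{i<j}u(x_i,x_j)+\sum_iu_1(x_i)+\text{const},
\end{equation}
where $u_1(x)=\frac12\lim_{y\to x}(u+\log d)-\int u(x,\cdot)\mu$ is bounded.

Let $\xi$ be white noise on real $1$-forms and $\mathcal A=W\xi$. This is a smooth random form whose restrictions to sets at distance more than $1$ are independent. For a real $1$-form $\alpha$, let $L_\alpha$ be the hermitian bundle $L$ with the connection $\nabla+i\alpha$ and the induced holomorphic structure. We introduce a parameter $\gamma$ by
$$t=\gamma^2/\pi,\qquad\beta=2-2t,$$
and for a finite configuration $x$ we set
$$\Psi(x)=\prod_i(1+f(x_i))e^{2tu_1(x_i)}\prod_{i<j}e^{2tu(x_i,x_j)}.$$

\begin{proposition}\label{prop:gauge}
There is a function $c(\gamma)$, holomorphic and nonzero for $|\gamma|^2<\pi$ and independent of $f$, such that for real $\gamma$ in this range
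\begin{equation}\label{eq:gauge}
Z(\beta,f)=c(\gamma)\int_{\mathcal P(\mu)}\Det^*\square_L\ \Xi_L\,dL .
\end{equation}
Here, with $\alpha=\gamma\mathcal A$,
$$\Xi_L=\E\Bigl[e^{\|\alpha\|^2/2\pi}\,\frac{\Det^*\square_{L_\alpha}}{\Det^*\square_L}\,\frac1{N!}\int_{M^N}\det[P_{L_\alpha}(x_i,x_j)]\,\Psi(x)\Bigr].$$
\end{proposition}

\begin{proof}
Put $\mu'=-d\alpha/2\pi$. The map $L\mapsto L_\alpha$ takes $\mathcal P(\mu)$ to $\mathcal P(\mu+\mu')$ and preserves $dL$. By Proposition \ref{prop:bose}, the integral over $L$ of $\Det^*\square_{L_\alpha}\det[P_{L_\alpha}(x_i,x_j)]$ is a constant times
$$e^{-2H(x;\mu+\mu')}=\exp\bigl(-2H(x;\mu)+2\langle q,G\mu'\rangle-\langle\mu',G\mu'\rangle\bigr).$$
Write $\alpha=\alpha'+\alpha''$ with $\alpha'$ closed and $\alpha''$ coexact. These parts are independent, and $\langle\mu',G\mu'\rangle=\|\alpha''\|^2/2\pi$. So this term cancels against part of the factor $e^{\|\alpha\|^2/2\pi}$.

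The remaining factor has expectation $\E e^{\|\alpha'\|^2/2\pi}=\prod(1-tw_j^2)^{-1/2}$, where the $w_j\in[-1,1]$ are the eigenvalues of $W$ on closed forms. The Gaussian variable $2\langle q,G\mu'\rangle$ has variance $2t\langle q,GW^2q\rangle$. We therefore obtain $\exp(-2H+t\langle q,GW^2q\rangle)\Psi$, up to a holomorphic nonzero function of $\gamma$. Now use \eqref{eq:split}.
\end{proof}

The range $\beta>2$ corresponds to imaginary $\gamma$. We shall reach it by continuing $\Xi_L$ analytically, with bounds that are uniform in $k$.

\subsection{The propagator}
Fix $L\in\mathcal P(\mu)$, and put $D=\sqrt2\,\dbar_L$ and $\widehat\square=DD^*$. Then $\Det^*\square_L=\Det\widehat\square$. The curvature of $L$ is close to $2\pi\,dA$, so the Bochner--Kodaira formula gives $\widehat\square\ge1$. With $R=D^*\widehat\square^{-1}$, define an operator on $\Omega^0(L)\oplus\Omega^{0,1}(L)$ by
\begin{equation}\label{eq:S}
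S=\begin{pmatrix}1&D^*\\D&0\end{pmatrix}^{-1}=\begin{pmatrix}P_L&R\\R^*&-\widehat\square^{-1}\end{pmatrix}.
\end{equation}
Passing to $L_\alpha$ adds to the matrix being inverted the term
$$v(\alpha)=\begin{pmatrix}0&a^*\\a&0\end{pmatrix},\qquad a=\sqrt2\,i\,\alpha^{0,1}.$$
We extend $v$ complex linearly to complex $1$-forms.

We say that two sets of data $(M,\rho,L)$, $(M',\rho',L')$ \emph{agree on $B(o,\ell)$} if they contain embedded geodesic discs of radius $\ell$, identified by an orientation preserving isometry that lifts to the hermitian bundles with their connections. The radius $\ell$ will always be large.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item We have $|\nabla^iS|\le C_id^{-1-i}$ for $d\le1$, and $|\nabla^iS|\le C_ie^{-4\kappa d}$ for $d\ge1$. Near the diagonal, $P_L$ is smooth and $\widehat\square^{-1}=O(1+|\log d|)$. In a holomorphic coordinate and frame, $R$ is a constant multiple of the Cauchy kernel plus a smooth kernel. All the bounds are absolute.
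\item If two sets of data agree on $B(o,\ell)$, then $S-S'$ is smooth on $B(o,\ell/2)^2$, and there $|\nabla^i(S-S')|\le C_ie^{-c\ell-2\kappa d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugation by $e^{\epsilon\phi}$, with $\phi$ a $1$-Lipschitz function, changes $D$ and $D^*$ by operators of norm $O(\epsilon)$. For small $\epsilon$ the conjugate of $\widehat\square$ is therefore still boundedly invertible. This is the Combes--Thomas argument, and it gives exponential decay of $\widehat\square^{-1}$ in $L^2$. Interior elliptic estimates and a local parametrix give the pointwise bounds. Since $DR=1$ and $RD=1-P_L$, the difference between $R$ and the Cauchy kernel has smooth $\dbar$-derivative in both variables. Hence it is smooth.

For (2), take a cutoff $\theta$ supported in $B(o,\ell)$ and equal to $1$ on $B(o,3\ell/4)$. On $B(o,\ell/2)^2$ we have $\widehat\square^{-1}-\widehat\square'^{-1}=-\widehat\square^{-1}[\widehat\square,\theta]\widehat\square'^{-1}$. By (1), this kernel and its derivatives are exponentially small in $\ell$. Take the geometric mean of this bound and the bound in (1).
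\end{proof}

\section{Factorization of the partition function}\label{sec:fact}

\subsection{Determinants in complex gauge fields}
Let $X\subset\Lambda$, and write $X^r$ for its $r$-neighborhood in $M$. To decouple distant parts of $X$ we shall modify $S$ within the following class.

\begin{definition}
A kernel $T$ on $X^{20}\times X^{20}$ is \emph{admissible} if
\begin{enumerate}
\item $T-S$ is smooth and $|\nabla^i(T-S)|\le C_*e^{-\kappa d}$ for $i\le6$;
\item $D$, acting in the first variable, annihilates the first rows of $T-S$ and $T^*-S$.
\end{enumerate}
Here $C_*$ is an absolute constant, large enough for the examples in Section \ref{sec:cluster}.
\end{definition}

We let $T$ act on $L^2$ sections over $X^{10}$, where its norm is at most $C$. Let $\theta$ be a smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $r=1,\frac12,\frac14,\dots$ put
$$T_r=T\cdot(\theta(d/r)-\theta(2d/r)),\qquad T_\infty=T\cdot(1-\theta(d)),\qquad T^\eta=T_\infty+\sum_{\eta\le r\le1}T_r .$$
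Consider a complex form $\alpha=\sum_{p\in X}\alpha_p$, with $\alpha_p$ smooth and supported in $B(p,2)$. Put $v=v(\alpha)$, $v_p=v(\alpha_p)$ and $\lambda_p=1+\|\alpha_p\|_{C^1}$. Schatten norms are denoted by $\|\cdot\|_1$ and $\|\cdot\|_3$; see \cite{Si} for these and for the determinants $\det$ and $\det_3$.

\begin{lemma}\label{lem:stability}
For admissible $T$ and trace class $B$, the limit
$${\det}_*(1+Tv+B)=\lim_{\eta\to0}\det(1+T^\eta v+B)$$
exists. Each determinant on the right has modulus at most $\exp(C\sum_{p\in X}\lambda_p^2+2\|B\|_1)$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:schatten}
\begin{gathered}
\|T_rv_p\|\le C\lambda_pr,\qquad\|T_rv_p\|_1\le C\lambda_p/r,\\
\|T_rv_p\|_3\le C\lambda_pr^{1/3},\qquad\|T_\infty v_p\|_1\le C\lambda_p .
\end{gathered}
\end{equation}
The first bound is Schur's test. For the second, cut $T_r$ over $B(p,2)$ into $O(r^{-2})$ pieces by a partition of unity at scale $r$. After dilation, each piece is $r$ times an operator on a fixed disc whose kernel is bounded in $C^6$. So each has trace norm $O(r)$. The third bound follows by interpolation. The fourth follows by summing over cells and using the exponential decay.

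Next we claim that
\begin{equation}\label{eq:cancel}
|\Tr(T_rv_pT_{r'}v_{p'})|\le Cr\lambda_p\lambda_{p'} .
\end{equation}
This trace vanishes unless $r/r'\in[\frac14,4]$ and $d(p,p')\le5$. Fix $x$, and let $\zeta$ be a holomorphic coordinate for $y$, centered and isometric at $x$. The matrix $v$ is off-diagonal, so Lemma \ref{lem:kernel}(1) gives
$$\operatorname{tr}\bigl[T(x,y)v_p(y)T(y,x)v_{p'}(x)\bigr]=b_1(x)\zeta^{-2}+b_2(x)\bar\zeta^{-2}+O(\lambda_p\lambda_{p'}/|\zeta|),$$
with $|b_i|\le C\lambda_p\lambda_{p'}$. The first two terms have mean zero on circles, and $d=|\zeta|(1+O(|\zeta|))$. Integration over $|\zeta|\sim r$ gives \eqref{eq:cancel}.

Thus $T^\eta v$ converges to $Tv$ in $\|\cdot\|_3$, and $\Tr(T^\eta v)^2$ converges. Also $\Tr T^\eta v=0$, because $T^\eta$ vanishes near the diagonal. The limit therefore exists, since $\det(1+V)=\det_3(1+V)\exp(\Tr V-\frac12\Tr V^2)$.

For the bound we split at a scale that depends on the size of the field. Let $\epsilon$ be a small absolute constant, and write $T^\eta v+B=V_1+V_2$ with
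$$V_1=\sum_{p\in X}\ \sum_{\eta\le r\le\epsilon/\lambda_p}T_rv_p .$$
The $p$-th term is supported in $B(p,3)^2$. So the terms fall into a bounded number of classes, each consisting of terms with disjoint supports. By \eqref{eq:schatten} and \eqref{eq:cancel},
$$\|V_1\|\le C\epsilon\le\tfrac12,\qquad\|V_1\|_3^3+|\Tr V_1^2|\le C\sum\lambda_p^2,\qquad\|V_2\|_1\le\frac C\epsilon\sum\lambda_p^2+\|B\|_1 .$$
Since $\Tr V_1=0$, the series for the logarithm gives $|\log\det(1+V_1)|\le C\sum\lambda_p^2$. Finally, $|\det(1+(1+V_1)^{-1}V_2)|\le\exp(2\|V_2\|_1)$.
\end{proof}

The next result compares $\det_*$ with the zeta regularization.

\begin{proposition}\label{prop:quillen}
There are an absolute constant $c_1$ and a real $1$-form $j$, depending on $L$, with $|j|\le C$, such that for real $\alpha$
$$\frac{\Det^*\square_{L_\alpha}}{\Det^*\square_L}=\exp\Bigl(\int\langle j,\alpha\rangle\,dA+c_1\|\alpha\|^2\Bigr){\det}_*(1+Sv).$$
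If two sets of data agree on $B(o,\ell)$, then $|j-j'|\le Ce^{-c\ell}$ on $B(o,\ell/2)$.
\end{proposition}

\begin{proof}
Use a subscript $s$ for objects attached to $L_{s\alpha}$, $0\le s\le1$. Since $h^1(L_{s\alpha})=0$, we have $S_s=(1+sSv)^{-1}S$. The usual variation formula is
$$\frac d{ds}\log\Det\widehat\square_s=2\operatorname{Re}\lim_{\epsilon\to0}\Tr\bigl(a\,e^{-\epsilon\square_s}R_s\bigr).$$
Let $R^0_s$ be Quillen's parametrix. It is a constant times $\partial_y\log d(x,y)^2$ times parallel transport in $L_{s\alpha}$ along the geodesic from $y$ to $x$. The difference $R_s-R_s^0$ is continuous near the diagonal; let $J_s$ be its restriction to the diagonal. By \cite[Thm.\ 2 and its proof]{Q}, the kernel of $e^{-\epsilon\square_s}R_s^0$ tends uniformly to zero on the diagonal. This is a local statement and does not require $D$ to be invertible. So the derivative equals $2\operatorname{Re}\int aJ_s$.

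Define $j$ by $\int\langle j,\alpha\rangle\,dA=2\operatorname{Re}\int aJ_0$. The asserted bounds on $j$ follow from Lemma \ref{lem:kernel}.

We compute $J_s-J_0$ by averaging over small circles about $x$. The kernel $R^0_s$ is $R^0_0\exp(-is\int_y^x\alpha)$, so the averages of $R_s^0-R_0^0$ tend to an absolute constant times $sa^*(x)$. This gives the term $c_1\|\alpha\|^2$. Next, $R_s-R_0$ is the upper right entry of
$$S_s-S=-sSvS+s^2(Sv)^2S_s .$$
The last operator has order $-3$, so it is trace class with a continuous kernel. The upper right entry of $SvS$ is $RaR$ plus a smooth kernel. Its circle averages tend to the principal value of the integral defining it on the diagonal. To see this, use $\frac1{(z-y)(y-z')}=\frac1{z-z'}\bigl(\frac1{z-y}-\frac1{z'-y}\bigr)$ and note that $(\bar z-\bar z')/(z-z')$ has mean zero. The remaining part of the derivative is therefore
$$-s\lim_{\eta\to0}\Tr(S^\eta v)^2+s^2\Tr\bigl((Sv)^3(1+sSv)^{-1}\bigr).$$
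Its integral over $[0,1]$ is $-\frac12\lim\Tr(S^\eta v)^2+\log\det_3(1+Sv)=\log\det_*(1+Sv)$.
\end{proof}

\subsection{Repulsion of the particles}
Return to an admissible $T$ and a complex $\alpha$. Suppose for the moment that $1+Tv$ is invertible. Let $P_\alpha$ be the upper left entry of $T_\alpha=(1+Tv)^{-1}T$. Admissibility and the identity $T_\alpha=T-TvT_\alpha$ give
$$(D+a)P_\alpha=0\quad\text{on }X^{10}.$$
The adjoint $P_\alpha^*$ satisfies the same equation with $\alpha$ replaced by $\bar\alpha$. In particular $P_\alpha$ has a smooth kernel. With $\langle\cdot,\cdot\rangle$ extended bilinearly, define
\begin{align*}
\mathcal D(\alpha)&=\exp\Bigl(\int\langle j,\alpha\rangle\,dA+\bigl(c_1+\tfrac1{2\pi}\bigr)\int\langle\alpha,\alpha\rangle\,dA\Bigr){\det}_*(1+Tv),\\
F_n(\alpha;x)&=\mathcal D(\alpha)\det[P_\alpha(x_i,x_l)]_{i,l\le n}.
\end{align*}
In the estimates that follow, $j$ may be any complex form bounded by an absolute constant.

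\begin{lemma}\label{lem:F}
For $x_1,\dots,x_n\in Q_X$,
$$|F_n(\alpha;x)|\le C^n\exp\Bigl(C\sum_{p\in X}\lambda_p^2\Bigr)\prod_{i<l}\min\Bigl(1,\frac{d(x_i,x_l)}4\Bigr)^{1/2}.$$
\end{lemma}

\begin{proof}
Take unit vectors $f_i,f_i'\in L^2(X^{10},L)$, and apply Lemma \ref{lem:stability} to $B=\sum z_i\langle\cdot,f_i\rangle Tf_i'$ with $|z_i|=1$. The coefficient of $z_1\cdots z_n$ in $\det_*(1+Tv+B)$ is $\det_*(1+Tv)\det[\langle P_\alpha f_l',f_i\rangle]$. By Cauchy's estimate,
\begin{equation}\label{eq:smeared}
\bigl|\mathcal D(\alpha)\det[\langle P_\alpha f_l',f_i\rangle]\bigr|\le C^n\exp\Bigl(C\sum\lambda_p^2\Bigr).
\end{equation}

Let $\lambda(x_i)$ be the sum of the $\lambda_p$ over $p\in X$ with $d(p,x_i)\le10$. On $B(x_i,7)$, choose a holomorphic frame of $L$ with norm bounded above and below. In this frame every solution $\phi$ of $(D+a)\phi=0$ is $e^b$ times a holomorphic function, where $b$ is a Cauchy transform of $a$ and $|b|\le C\lambda(x_i)$. This has two consequences. First, by the mean value property, evaluation of $\phi$ at a point of $B(x_i,6)$ is the inner product with a vector of norm at most $e^{C\lambda(x_i)}$. Second, Jensen's formula on a coordinate disc of radius $5$ gives
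\begin{equation}\label{eq:jensen}
|\phi(x_i)|\le e^{C\lambda(x_i)}\sup_{B(x_i,6)}|\phi|\ \prod_y\min\bigl(1,d(x_i,y)/4\bigr),
\end{equation}
for any set of zeros $y$ of $\phi$.

Consider $\mathcal D(\alpha)\det[P_\alpha(y_i,x_l)]$ as a function of $y_1,\dots,y_n$. It is alternating, and it solves the equation in each variable. Start at $y=x$ and apply \eqref{eq:jensen} in $y_1$, using the zeros $x_2,\dots,x_n$. Then apply it in $y_2$, using the zeros $x_3,\dots,x_n$, and so on. At the end each $y_i$ is some point of $B(x_i,6)$. There the function is bounded by \eqref{eq:smeared} and the first consequence above, used for both $P_\alpha$ and $P_\alpha^*$. We obtain
$$|F_n|\le\exp\Bigl(C\sum_p\lambda_p^2+C\sum_i\lambda(x_i)\Bigr)\prod_{i<l}\min\bigl(1,d(x_i,x_l)/4\bigr).$$
Let $n_p$ be the number of points in $Q_p$. The square root of the last product is at most $2^{-\sum n_p(n_p-1)/4}$. For every $\epsilon>0$ we have $C\sum\lambda(x_i)\le\epsilon\sum n_p^2+C_\epsilon\sum\lambda_p^2$. Choosing $\epsilon$ small gives the result.
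\end{proof}

The bound is uniform where $1+Tv$ is invertible, and $\det_*$ equals $1$ at $\alpha=0$. By Riemann's extension theorem, $F_n$ is therefore defined for all $\alpha$ and satisfies the same bound. It is holomorphic in any finite set of parameters on which $\alpha$, $T$ and $j$ depend holomorphically. It depends only on the restriction of $T$ to a neighborhood of $\operatorname{supp}\alpha\cup\{x_i\}$.

\subsection{The cluster expansion}\label{sec:cluster}
Put $\widehat\Psi(x_1,\dots,x_n)=\sum_{I\subset\{1,\dots,n\}}(-1)^{n-|I|}\Psi(x_I)$. For $Y\subset X$ and an admissible $T$, define
\begin{align*}
\Xi(Y)&=\E\sum_{n\ge0}\frac1{n!}\int_{Q_Y^n}F_n\Bigl(\gamma\sum_{p\in Y}\psi_p\mathcal A\,;x\Bigr)\widehat\Psi(x),\\
\widehat\Xi(X)&=\sum_{Y\subset X}(-1)^{|X\setminus Y|}\,\Xi(Y).
\end{align*}
When $T=S$, the quantity $\Xi(Y)$ does not depend on $X$. The correlation functions of the determinantal process of a projection are the minors of its kernel. So, by Proposition \ref{prop:quillen}, for $T=S$ and small real $\gamma$,
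\begin{equation}\label{eq:mobius}
\Xi_L=\Xi(\Lambda)=\sum_{X\subset\Lambda}\widehat\Xi(X).
\end{equation}
We use this to define $\Xi_L$ for complex $\gamma$.

\begin{lemma}\label{lem:small}
There is an absolute $\gamma_1>0$ such that $\Xi(Y)$ is holomorphic for $|\gamma|<\gamma_1$. If $0<\delta<1$, $|\gamma|<\delta\gamma_1$ and $\|f\|\le\delta$, then $|\widehat\Xi(X)|\le(C\delta)^{|X|}$.
\end{lemma}

\begin{proof}
We have $|u|\le C\log(4/d)$ for $d\le1$, and $u=0$ elsewhere. So for small $|\gamma|$,
$$|\widehat\Psi(x)|\le\prod_i(3+2|f(x_i)|)\prod_{i<l}\min\bigl(1,d(x_i,x_l)/4\bigr)^{-1/2}.$$
The last product cancels the one in Lemma \ref{lem:F}. For $\|f\|\le1$ it follows that
$$|\Xi(Y)|\le C^{|X|}\,\E\exp\Bigl(C|\gamma|^2\sum_{p\in X}\|\psi_p\mathcal A\|_{H^3}^2\Bigr).$$
The sum is a nonnegative quadratic form in $\xi$, with norm at most $C$ and trace at most $C|X|$. Hence the expectation is at most $C^{|X|}$ when $|\gamma|<\gamma_1$. This proves holomorphy, and also $|\widehat\Xi(X)|\le C^{|X|}$.

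Now replace $(\gamma,f)$ by $(z\gamma,zf)$. Write each factor of $\Psi$ as $1+O(z)$ for one particle, or $1+O(z^2)$ for a pair, and expand. Then $\widehat\Psi$ is the sum of the terms that involve every particle, so $\widehat\Psi(x_1,\dots,x_n)=O(z^n)$. Regard the indicators $1_Y(p)$ as variables. The coefficient of $z^i$ in $F_n$ is a polynomial of degree $i$ in them, and the indicator function of $Q_Y^n$ is one of degree $n$. So the coefficient of $z^l$ in $\Xi(Y)$ has degree at most $l$. The alternating sum over $Y$ annihilates polynomials of degree less than $|X|$. Thus $\widehat\Xi(X)$ vanishes to order $|X|$ at $z=0$. Apply Schwarz's lemma on $|z|\le1/\delta$.
\end{proof}

Join two points of $X$ if their distance is at most $50$, and let $X_1,X_2,\dots$ be the connected components. For each pair $e=\{i,l\}$ with $i\ne l$, put $d_e=d(X_i,X_l)$ and introduce a complex parameter $s_e$. Let $S^s$ equal $S$ on each block $X_i^{20}\times X_i^{20}$, and $s_eS$ on $X_i^{20}\times X_l^{20}$. By Lemma \ref{lem:kernel} and \eqref{eq:S}, $S^s$ is admissible when $|s_e|\le2e^{\kappa d_e}$ for all $e$.

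Write $\widehat\Xi(X;s)$ for the value of $\widehat\Xi(X)$ at $T=S^s$. Suppose the components are divided into two groups, and all $s_e$ between the groups vanish. Then $T$ is block diagonal, so $F_n$ factors. The function $\widehat\Psi$ factors because $u$ has range $1$, and the gauge fields on the two groups are independent. Hence $\widehat\Xi(X;s)$ is the product of the corresponding quantities for the two groups.

For a graph $\mathcal G$ whose vertices are the components of $X$, put
$$\mathcal K(X,\mathcal G)=\sum_{\mathcal G'\subset\mathcal G}(-1)^{|\mathcal G\setminus\mathcal G'|}\,\widehat\Xi(X;1_{\mathcal G'}),\qquad\mathcal K(X)=\sum_{\mathcal G\text{ connected}}\mathcal K(X,\mathcal G).$$
Then $\widehat\Xi(X;1)=\sum_{\mathcal G}\mathcal K(X,\mathcal G)$, and each term factors over the connected components of $\mathcal G$. So \eqref{eq:mobius} becomes
\begin{equation}\label{eq:polymer}
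\Xi_L=\sum_{\mathcal F}\prod_{X\in\mathcal F}\mathcal K(X),
\end{equation}
where $\mathcal F$ runs over families of nonempty subsets of $\Lambda$ at mutual distances greater than $50$.

\begin{proposition}\label{prop:cluster}
There is an absolute $\delta>0$ such that for $|\gamma|<\delta\gamma_1$ and $\|f\|\le\delta$,
$$\Xi_L=\exp\sum_{Y\subset\Lambda}U(Y),\qquad\sum_{Y\ni p}|U(Y)|\,e^{\kappa\diam Y/4}\le1\quad\text{for all }p\in\Lambda.$$
The term $U(Y)$ is holomorphic in $(\gamma,f)$ and depends on $f$ only through $f|_{Q_Y}$. Suppose two sets of data agree on $B(o,\ell)$, and their sets $\Lambda$ and functions $f$ agree on $B(o,\ell/2)$. Then
\begin{equation}\label{eq:compare}
\sum_{p\in Y\subset B(o,\ell/4)}|U(Y)-U'(Y)|\le Ce^{-c\ell}\quad\text{for all }p.
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{lem:small} and Schwarz's lemma in each $s_e$ give
$$|\mathcal K(X,\mathcal G)|\le(C\delta)^{|X|}\prod_{e\in\mathcal G}e^{-\kappa d_e}.$$
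Let $\mathcal T(X)$ be the length of a shortest tree with vertex set $X$. If $\mathcal G$ is connected, then $\sum_{e\in\mathcal G}d_e\ge\mathcal T(X)-50|X|$. Moreover $\prod_e(1+e^{-\kappa d_e/2})\le C^{|X|}$, the product being over all pairs. Therefore
$$|\mathcal K(X)|\le(C\delta)^{|X|}e^{-\kappa\mathcal T(X)/2}.$$
By Cayley's formula, the sum of $e^{-\kappa\mathcal T(X)/4}$ over sets of cardinality $n$ containing a given point is at most $C^n$. Put $b(X)=\kappa(\mathcal T(X)+50)/4$. For small $\delta$ we conclude that, for every $X_0$,
$$\sum_{X:\,d(X,X_0)\le50}|\mathcal K(X)|\,e^{|X|+b(X)}\le|X_0| .$$

This is the hypothesis of the theorem of Koteck\'y and Preiss \cite{KP} for \eqref{eq:polymer}. A \emph{cluster} is a collection of sets that is connected under the relation $d\le50$. The theorem states that $\Xi_L\ne0$ and that $\log\Xi_L$ is a sum over clusters. Each term is a holomorphic function of the numbers $\mathcal K(X)$ for $X$ in the cluster. Further, the moduli of the terms for clusters within distance $50$ of $X_0$, weighted by $\exp\sum b(X)$, have sum at most $|X_0|$. Let $U(Y)$ be the sum over clusters with union $Y$. Since $\diam Y\le\sum(\mathcal T(X)+50)$, the first assertions follow.

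For \eqref{eq:compare}, note that $u$, $u_1$, the $\psi_p$ and the law of $\mathcal A$ are the same for both sets of data near $B(o,\ell/4)$. Only $S$ and $j$ differ. Replace them by $S+z(S'-S)$ and $j+z(j'-j)$, with $|z|\le e^{c\ell}$. By Lemma \ref{lem:kernel}(2) and Proposition \ref{prop:quillen}, the decoupled kernels remain admissible and the form remains bounded. So all the estimates above hold for sets in $B(o,\ell/4)$. Thus $z\mapsto(U(Y))_{p\in Y\subset B(o,\ell/4)}$ maps this disc holomorphically into the unit ball of $\ell^1$. Apply Schwarz's lemma to compare $z=0$ and $z=1$.
\end{proof}

\subsection{Screening}

\begin{theorem}\label{thm:micro}
There is an absolute $\epsilon_0>0$ such that the following hold, uniformly for complex $\beta$ with $|\beta-2|<\epsilon_0$.
\begin{enumerate}
\item For large $k$ we have $Z(\beta,0)\ne0$ and
$$|\tau_r(x)|\le(Cr)^r\bigl(e^{-\kappa\diam\{x_i\}/4}+O(e^{-c_M\sqrt k})\bigr).$$
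\item There are functions $\tau_r^\infty$ on $\C^r$, holomorphic in $\beta$, invariant under rigid motions, and bounded by $(Cr)^re^{-\kappa\diam\{\zeta_i\}/4}$, with the following property. If $M$ contains a flat disc of radius $\ell\ge c_M\sqrt k$ on which $\mu=dA$, then $\tau_r-\tau_r^\infty$ is exponentially small in $\sqrt k$ for points within $\ell/8$ of its center.
\end{enumerate}
\end{theorem}

\begin{proof}
Both sides of \eqref{eq:gauge} are holomorphic for $|\gamma|<\delta\gamma_1$, so the identity holds on this disc. Its image under $\beta=2-2\gamma^2/\pi$ is a disc about $2$.

Any two bundles $L,L'\in\mathcal P(\mu)$ have the same curvature, so they agree on every disc of radius $c_M\sqrt k$. Apply \eqref{eq:compare} with $o=p$ for each $p\in\Lambda$, and bound the sets $Y$ of large diameter by Proposition \ref{prop:cluster}. This gives $\Xi_{L'}=\Xi_L(1+O(e^{-c_M\sqrt k}))$. The weights $\Det^*\square_L$ in \eqref{eq:gauge} are positive. Hence $Z(\beta,f)\ne0$, and for any one $L$ and all $\|f\|\le\delta$,
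$$\log\frac{Z(\beta,f)}{Z(\beta,0)}=\sum_Y\bigl(U(Y;f)-U(Y;0)\bigr)+O(e^{-c_M\sqrt k}).$$
Take $f=\sum_{i\le r}z_if_i$ with $|z_i|\le\delta/r$, where $f_i$ is supported in a cell $Q_{p_i}$ and has $L^1$ norm one. The coefficient of $z_1\cdots z_r$ on the left is $\int\tau_r\,f_1\otimes\dots\otimes f_r$. On the right, only sets $Y$ containing all the $p_i$ contribute to it. Cauchy's estimate gives (1).

The same argument with \eqref{eq:compare} compares two sets of data that agree on $B(o,\ell)$. We first choose $\Lambda$ in $B(o,\ell/2)$ and then complete it in each surface. On $B(o,\ell/8)$, the two functions $\tau_r$ then differ by a quantity exponentially small in $\ell$ and in the two values of $\sqrt k$. Applied to flat square tori with $\nu=0$, this shows that $\tau_r$ has a limit $\tau_r^\infty$ as $k\to\infty$. The identification of flat discs may be any rigid motion, which gives the invariance. Comparing $M$ with a large torus gives the last assertion.
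\end{proof}

\section{Asymptotics of the free energy}

\subsection{Dependence on the curvature}
From now on $K$, $G$ and $m$ refer to the metric $\rho_1$ of area one, and $\beta$ is real. Near $p\in M$, choose a holomorphic coordinate $z$ with
$$dA_1=e^{2\sigma}d^2z,\qquad\sigma=-K(p)|z|^2/4+O(|z|^3).$$
This can be done uniformly in $p$. Put $\zeta=\sqrt k\,z$, and regard $\tau_r$ as a density with respect to $\prod d^2\zeta_i$. We keep $\zeta_1$ bounded and the other points in a small disc $|z|\le r_0$. Outside this disc $\tau_r=O(e^{-c_M\sqrt k})$. Write $O_*(\epsilon)$ for a quantity bounded by a constant times $\epsilon\exp(-c_M\max|\zeta_i|)$. For a polynomial $V$ on $\C$, put
$$\mathcal L_rV=\tau^\infty_r(\zeta)\sum_iV(\zeta_i)+\int_\C V(\zeta')\,\tau_{r+1}^\infty(\zeta,\zeta')\,d^2\zeta'.$$

\begin{proposition}\label{prop:expand}
Let $V'=\frac{\pi\beta}{16}|\zeta|^4-\frac{4-\beta}8|\zeta|^2$ and $V''=-\frac{\pi\beta}2|\zeta|^2$. There is an odd polynomial $V_p$, of degree at most five and with bounded coefficients, such that uniformly in $p$
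$$\tau_r=\tau_r^\infty+k^{-1}\mathcal L_r\bigl(K(p)V'+\nu(p)V''\bigr)+k^{-3/2}\mathcal L_rV_p+O_*(k^{-2}).$$
\end{proposition}

\begin{proof}
We deform the data to data that are flat near $p$. Let $\nabla^2$ be the euclidean laplacian in $z$, and solve
$$\nabla^2\Phi_0=-2\pi(e^{2\sigma}-1),\qquad\nabla^2\Phi_1=-2\pi\nu e^{2\sigma}$$
near $p$. After subtracting harmonic polynomials,
$$\Phi_0=\tfrac\pi{16}K(p)|z|^4+O(|z|^5),\qquad\Phi_1=-\tfrac\pi2\nu(p)|z|^2+O(|z|^3).$$
Cut off both functions outside a small disc, and put $\Phi=k\Phi_0+\Phi_1$. For $0\le s\le1$ define
$$dA_s=dA_1+\frac{1-s}{2\pi}\nabla^2\Phi_0\,d^2z,\qquad\mu_s=\mu+\frac{1-s}{2\pi}\nabla^2\Phi\,d^2z .$$
If the disc is small, $dA_s$ is positive. It has total area one, and $\mu_s=(k+\nu_s)dA_s$ with $\nu_s$ independent of $k$. As $s$ and $p$ vary, these data form a compact family, so Theorem \ref{thm:micro} applies uniformly. Near $p$ we have $dA_0=d^2z$ and $\mu_0=k\,d^2z$. So at $s=0$, Theorem \ref{thm:micro}(2) gives $\tau_r=\tau_r^\infty+O_*(k^{-2})$.

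Write $dA_s=e^{2\sigma_s}dA_0$. By \eqref{eq:rules}, the gas at $s$ is the gas at $0$ reweighted by $\exp\sum V_s(x_i)$, where
$$V_s=\beta s\Phi+(2-\beta/2)\sigma_s .$$
Take densities with respect to $k\,dA_0$. Differentiating \eqref{eq:tau} gives
\begin{equation}\label{eq:flow}
\partial_s\tau_r(x)=\tau_r(x)\sum_i\dot V_s(x_i)+\int_M\dot V_s(y)\,\tau_{r+1}(x,y)\,k\,dA_0(y).
\end{equation}
Near $p$ we have $\dot\sigma_s=\sigma+O(|z|^4)$. Taylor expansion therefore gives
$$\dot V_s=k^{-1}\bigl(K(p)V'+\nu(p)V''\bigr)+k^{-3/2}V_p+O\bigl(k^{-2}(1+|\zeta|)^6\bigr),$$
and $\dot V_s=O(k)$ on all of $M$. By Theorem \ref{thm:micro}(1), the right side of \eqref{eq:flow} is $O_*(k^{-1})$. Hence $\tau_r=\tau_r^\infty+O_*(k^{-1})$ for all $r$ and $s$. Substitute this into \eqref{eq:flow} and integrate in $s$.
\end{proof}

The coefficients for $r=1$ are determined by two examples. On a flat torus with $\nu=0$ or $\nu=1$, symmetry gives $\tau_1=1+\nu/k$. On the round sphere with $\nu=0$, it gives $\tau_1=1$. Also $\mathcal L_1V_p(0)=0$ by parity. It follows that
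\begin{equation}\label{eq:sumrules}
\tau_1^\infty=1,\qquad\mathcal L_1V''(0)=1,\qquad\mathcal L_1V'(0)=0 .
\end{equation}
On a general surface we therefore have
\begin{equation}\label{eq:density}
\tau_1=1+\nu/k+O(k^{-2}).
\end{equation}
Since $\mathcal L_1V(0)=\int Vh_\beta$ whenever $V(0)=0$, the identities \eqref{eq:sumrules} give
\begin{equation}\label{eq:moments}
\int|\zeta|^2h_\beta=-\frac2{\pi\beta},\qquad\int|\zeta|^4h_\beta=-\frac{4(4-\beta)}{\pi^2\beta^2}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:screening}}
Take any $\beta_*\in(2,2+\epsilon_0)$; it will be decreased in Section \ref{sec:cor}. By \eqref{eq:rules}, the gas \eqref{eq:gas} is the gas of Section \ref{sec:micro} with $k=N$ and $\nu=\Delta\varphi/2\pi\beta$, where $\Delta$ is taken in the metric of area one. The rescaled diameter of $M$ is $O(\sqrt N)$, so Theorem \ref{thm:micro}(1) gives (2).

By Proposition \ref{prop:expand}, the rescaled correlation functions converge locally uniformly. The limiting $r$-point correlation function is at most $C^rr!$, by the bound on $\tau_r^\infty$. So the moments of the number of points in bounded sets converge, and the limits determine the law. This gives a point process $\Pi_\beta$ with truncated functions $\tau_r^\infty$, and proves (3). Part (1) follows from Theorem \ref{thm:micro}(2) and \eqref{eq:sumrules}. \qed

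\subsection{Proof of Theorem \ref{thm:free}}
Work in the metric of area one. Fix $\nu$ of mean zero, let $\mu=(N+\nu)dA$, and let $Z(\beta)=\frac1{N!}\int e^{-\beta H(x;\mu)}$. For $\nu=\Delta\varphi/2\pi\beta$, \eqref{eq:rules} gives
$$\log Z_N(\beta,\varphi)=\log Z(\beta)+N\int\varphi\,dA+\frac1{4\pi\beta}\int|\nabla\varphi|^2dA .$$
So it suffices to show that, for each fixed $\nu$, $\log Z(\beta)$ has the expansion stated for $\varphi=0$.

We begin at $\beta=2$, as in \cite{Bo}. Write $L\in\mathcal P(\mu)$ as $L_1^N\otimes E$, where $L_1$ has Chern form $dA$ and $E$ has degree $g-1$. Finski's expansion of the analytic torsion \cite[Thms.\ 1.1, 1.3 and Rem.\ 1.2]{Fi} is uniform as $E$ varies over the Jacobian. In our normalization it reads
$$\log\Det^*\square_L=-\Bigl(\frac N2+\frac\chi{12}\Bigr)\log2N-\chi\Bigl(\zeta'(-1)+\frac{\log2\pi}{12}+\frac1{24}\Bigr)+O\Bigl(\frac{\log N}N\Bigr).$$
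Integrating Proposition \ref{prop:bose} over $M^N$ gives $Z(2)=C_{g,N}^{-1}(\Det^*\Delta)^{1/2}\int\Det^*\square_L\,dL$. For $g\ge1$ this is the required expansion, with
$$\mathsf f(2)=\tfrac12\log2\pi^2,\qquad\mathsf c(2)=2\zeta'(-1)-\tfrac16+\tfrac1{12}\log2\pi^2 .$$
For $g=0$, the same two formulas reduce the claim to the round sphere with $\nu=0$. There
$$Z(2)=\pi^{N/2}e^{N^2/2}\,N!^{-N}\prod_{i<N}i!^2,\qquad\Det^*\Delta=(4\pi)^{-2/3}e^{1/2-4\zeta'(-1)} .$$
The expansions of Stirling and Barnes give the claim with the same $\mathsf f(2)$ and $\mathsf c(2)$.

Next, $\partial_\beta\log Z=-\E H$, where the expectation is now over the gas. Regard $\tau_1$ and $\tau_2$ as measures. Since $N$ is fixed, the marginal of $\tau_2$ is $-\tau_1$. Put $\widetilde G(x,y)=G(x,y)-\frac12m(x)-\frac12m(y)$. Then
$$\E H=\frac12\iint\widetilde G\,\tau_2+\frac12\langle\tau_1-\mu,G(\tau_1-\mu)\rangle .$$
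By \eqref{eq:density}, the last term is $O(N^{-2})$. In the coordinate $z$ at $p$,
$$\widetilde G(p,z)=-\log|\zeta|+\tfrac12\log N+b_p(z),$$
where $b_p$ is smooth, $b_p(0)=0$, and $\nabla^2b_p(0)=2\pi+\frac12\Delta m(p)$. Up to an exponentially small error,
$$\frac12\iint\widetilde G\,\tau_2=\frac N2\int_MdA(p)\int\widetilde G(p,\zeta/\sqrt N)\,\tau_2(0,\zeta)\,d^2\zeta .$$
We insert Proposition \ref{prop:expand} and treat the three terms of $\widetilde G$ in turn. As functions of $\zeta$, the first two terms of the expansion of $\tau_2(0,\zeta)$ are radial, and the third is odd.

The constant $\frac12\log N$ contributes $-\frac N4\log N$.

Since $\int K\,dA=2\pi\chi$ and $\int\nu\,dA=0$, the term $-\log|\zeta|$ contributes $Ne_0(\beta)+\chi e_1(\beta)+O(1/N)$. The functions
$$e_0=-\tfrac12\int h_\beta\log|\zeta|\,d^2\zeta,\qquad e_1=-\pi\int\mathcal L_2V'(0,\zeta)\log|\zeta|\,d^2\zeta$$
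are continuous and do not depend on the surface.

Finally, expand $b_p(\zeta/\sqrt N)$ to third order. By parity, its odd terms contribute $O(1/N)$. By \eqref{eq:moments}, its quadratic term contributes
$$\frac12\int_M\frac{\nabla^2b_p(0)}4\,dA(p)\cdot\Bigl(-\frac2{\pi\beta}\Bigr)+O(1/N)=-\frac1{2\beta}+O(1/N).$$

Altogether, uniformly on $[2,\beta_*]$,
$$\partial_\beta\log Z=\tfrac14N\log N-Ne_0(\beta)-\chi e_1(\beta)+\frac1{2\beta}+O(1/N).$$
Integration from $2$ proves the theorem, with $\mathsf f'=-e_0$ and $\mathsf c'=-e_1$. \qed

\subsection{Proof of Corollary \ref{cor:rules}}\label{sec:cor}
The identity $\int h_\beta=-1$ is the limit of $\int\tau_2(x,\cdot)=-\tau_1(x)$. The other two sum rules are \eqref{eq:moments}.

By the first sum rule, the variance in (2) equals $-\int h_\beta(\zeta)\,|RU\setminus(RU+\zeta)|\,d^2\zeta$. By dominated convergence it is asymptotic to $-\pi^{-1}R\,|\partial U|\int|\zeta|h_\beta$. On a flat torus, $P_L$ is a periodization of the Bargmann kernel. So Proposition \ref{prop:bose} shows that $\Pi_2$ is the Ginibre process, with $h_2=-e^{-\pi|\zeta|^2}$. The coefficient is thus positive at $\beta=2$, and by continuity on $[2,\beta_*]$ if $\beta_*$ is close enough to $2$.

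For (3), put $\epsilon=\beta-2$ and $s=\pi|\zeta|^2$. Theorem \ref{thm:micro}(2) and Cauchy's estimate give
\begin{equation}\label{eq:taylor}
h_\beta=-e^{-s}+\epsilon\,\dot h(s)+O(\epsilon^2e^{-c\sqrt s}),\qquad\dot h=\partial_\beta h_\beta\big|_{\beta=2}.
\end{equation}
To find $\dot h$, work on a flat torus of area $N$, and let $\Gamma(x,y)=\tau_2(x,y)+\delta(x-y)$. Differentiation of the Gibbs measure gives
\begin{align*}
-\partial_\beta\tau_2(x,y)={}&G(x,y)\tau_2(x,y)+\int\bigl(G(x,z)+G(y,z)\bigr)\tau_3(x,y,z)\,d^2z\\
&+\iint G(z,z')\Bigl(\tfrac12\tau_4(x,y,z,z')+\Gamma(x,z)\Gamma(y,z')\Bigr)d^2z\,d^2z' .
\end{align*}
The right side is unchanged if a constant is added to $G$. By Theorem \ref{thm:micro}, we may therefore let $N\to\infty$ and replace $G(z,z')$ by $-\log|z-z'|$. At $\beta=2$ this is Jancovici's first order integral of Ginibre correlations. Its value \cite{Ja} is
$$\dot h(s)=\Ei(-s)-\tfrac12\Ei(-s/2)+e^{-s}\bigl(\tfrac12\Ei(s/2)-\log s-\gamma_E\bigr),$$
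where $\Ei$ is the exponential integral and $\gamma_E$ is Euler's constant. In particular $\dot h(s)\sim2e^{-s/2}/s$ as $s\to\infty$.

Let $s$ be the large solution of $se^{-s/2}=\epsilon$. Then \eqref{eq:taylor} gives $h_\beta=(1+o(1))\epsilon^2/s^2$ as $\epsilon\downarrow0$. So $h_\beta$ is positive at this distance for all $\beta\in(2,\beta_*]$, after decreasing $\beta_*$ once more. It is also negative somewhere, because $\int h_\beta=-1$. \qed

\end{document}
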